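\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Buffon needles of a fixed direction]{Buffon needles of a fixed direction landing near the Sierpinski gasket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exponent of decay for individual projections of the one-dimensional Sierpinski gasket. Outside a set of directions of Hausdorff dimension zero, described by an explicit Diophantine condition, the projection of the $n$th generation has length between $c/n$ and $n^{-1+o(1)}$. The same holds for the four-corner Cantor set and for every planar set generated by $L$ homotheties of ratio $1/L$ with disjoint images.
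\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The Sierpinski gasket of dimension $1$ and the four-corner Cantor set belong to the following family. Take $L\ge3$ points $z_1,\dots,z_L$ in the plane, not all on a line. Let $\G$ be the nonempty compact set with $\G=\bigcup_a (z_a+\G)/L$, and assume that the $L$ pieces are disjoint. For a word $w$ in the alphabet $\A=\{1,\dots,L\}$ put $y_w=\sum_k L^{-k}z_{w_k}$, and let
$$
\G_n=\bigcup_{w\in\A^n}B(y_w,L^{-n}).
$$
Write $\pi_\theta$ for the orthogonal projection onto the line of direction $\theta$. Besicovitch's theorem gives $|\pi_\theta\G_n|\to0$ for almost every $\theta$. The Buffon needle problem asks for the rate.

Most of what is known concerns the average over $\theta$, the Favard length. It is at least $c/n$ (Mattila \cite{M}), and at least $c\log n/n$ for the two classical sets (Bateman and Volberg \cite{BaV}). Peres and Solomyak \cite{PS} gave the first upper bound, and Nazarov, Peres and Volberg \cite{NPV} proved a power law for the four-corner set. For the gasket, Bond and Volberg obtained $e^{-c\sqrt{\log\log n}}$ in \cite{BV1} and a power law in \cite{BV2}, where the bound $e^{-c\sqrt{\log n}}$ is proved for general configurations; see also \cite{BLV}. Recently Marshall and Uriarte-Tuero \cite{MU} reached $(\log n)^C/n$ for the four-corner set.

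An average does not see a null set of directions, and much less is known when the direction is fixed. Every projection of the gasket with irrational slope has length zero, by Kenyon \cite{K}. It has dimension one, by Hochman's solution \cite{H} of a conjecture of Furstenberg, and Shmerkin \cite{S2} extended this to all $L^q$ dimensions. For such a slope these theorems place $|\pi_\theta\G_n|$ between $e^{-o(n)}$ and $o(1)$. Upper bounds uniform in the direction are proved in \cite{JMMR} for specially built sets with rotations. In dimensions above one, exceptional sets of dimension zero are obtained by splitting off a convolution factor with Fourier decay \cite{S1}. At dimension one there is no entropy to spare for such a factor.

Our goal is to determine the exponent of decay for each direction outside a set of dimension zero. The directions to be excluded are those which lie close to vectors with few nonzero digits. Let $\E=\{z_a-z_b:a,b\in\A\}$.

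\medskip
\noindent{\bf Definition.} A direction $\theta$ is \emph{admissible} if there is $\kappa\in(0,1/2)$ such that the following holds for all large $j$. Whenever $z$ is a sum of at most $\kappa j$ vectors $L^k\zeta$ with $\zeta\in\E$, $0\le k\le j$,
\begin{equation}\label{D}
|z|\ge L^{j/2}\quad\Longrightarrow\quad|\pi_\theta z|\ge L^{\kappa j}.
\end{equation}

For the gasket this forbids very good approximations of the slope by ratios of integers with few nonzero signed ternary digits. As in \cite{NPV,BV1}, we work with the counting function
$$
f_{n,\theta}=\sum_{w\in\A^n}\chi_{\pi_\theta B(y_w,L^{-n})}.
$$
Its $L^2$ norm is governed by the differences between projected centers lying in distinct first-generation pieces. With $x_w=\pi_\theta y_w$, these are recorded by the measure
$$
F_j=L^{-j}\sum_{w,w'\in\A^j,\ w_1\ne w_1'}\delta_{L^j(x_w-x_{w'})}.
$$

We will show that $F_j$ equidistributes exponentially fast. Section \ref{sec:fourier} deduces this, and then both estimates for the length, from two facts. The first, proved in the combinatorial Section \ref{sec:comb}, is that $F_j$ does not concentrate on short intervals. The second, proved in Section \ref{sec:add}, is that the Riesz product associated with $\pi_\theta\G$ spreads out under convolution. It takes the place of integration in $\theta$. The standard tools, including two theorems of Shmerkin, are collected in Section \ref{sec:lemmas}.

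Here are the main results.

\begin{theorem}\label{main}
The directions which are not admissible form a set of Hausdorff dimension zero. If $\theta$ is admissible, there is $\varrho=\varrho(\theta)>0$ such that
\begin{equation}\label{L2}
\|f_{n,\theta}\|_2^2=4\varrho\, n+O_\theta(1),
\end{equation}
and for every $\e>0$ and $n\ge1$,
$$
\frac1{\varrho\, n+C_\theta}\le|\pi_\theta\G_n|\le\frac{C_{\theta,\e}}{n^{1-\e}}.
$$
\end{theorem}

\begin{theorem}\label{pairs}
Let $\theta$ be admissible and $Q>0$. There are $c,C>0$ such that, for every Lipschitz function $g$ supported in $[-Q,Q]$ and every $j\ge1$,
$$
\Big|\int g\,dF_j-\varrho\int g(s)\,ds\Big|\le CL^{-cj}\operatorname{Lip}(g).
$$
\end{theorem}

The separation hypothesis of \cite{H,S2} would not suffice here. In Section \ref{sec:disc} we exhibit slopes which are not Liouville numbers and for which $|\pi_\theta\G_n|\le\exp(-n^{1-\e})$.

\section{The Fourier-analytic part}\label{sec:fourier}

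Through Section \ref{sec:add}, $\theta$ is a fixed admissible direction. The constants $c,C$ may depend on $\theta$ and on the points $z_a$. Fix linearly independent $\zeta,\zeta'\in\E$ and put $d=\pi_\theta\zeta$, $d'=\pi_\theta\zeta'$. Applying \eqref{D} to $L^j(a\zeta+b\zeta')$, $a,b\in\Z$, shows that $d$ and $d'$ are linearly independent over the rationals.

Let $\mu$ be the uniform product measure on infinite words, and $\nu$ its image under $w\mapsto x_w$. Put
$$
\phi(\xi)=\frac1L\sum_{a\in\A}e^{-2\pi i\xi\pi_\theta z_a},\qquad
\Phi_p(\xi)=\prod_{k=1}^p\phi(L^{-k}\xi),
$$
so that $\widehat\nu(\xi)=\Phi_p(\xi)\widehat\nu(L^{-p}\xi)$. Let $N(m)$ be the largest number of words $w\in\A^m$ for which $x_w$ lies in one interval of length $L^{-m}$. By Lemma \ref{sieve},
\begin{equation}\label{N}
N(m)=L^{o(m)},\qquad
\sum_{i\in I\cap\Z}\ \max_{[i,i+1]}|\Phi_m|^2\le CN(m)\quad\text{if }|I|\le L^m.
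\end{equation}
In particular $F_j([-Q,Q])\le C_QN(j)$. Define a function on $\Z$ by
$$
\lambda_{p,\delta}(i)=\max_{[i,i+1]}|\Phi_p|^2\quad\text{if }L^{(1-\delta)p}\le|i|\le L^{(1+\delta)p},
$$
and $\lambda_{p,\delta}(i)=0$ otherwise. The two facts announced above are as follows.

\begin{proposition}\label{nonconc}
There is $c_1>0$ such that, for each $Q$ and all large $j$, every interval $I\subset[-Q,Q]$ with $|I|\le L^{-j}$ satisfies $F_j(I)\le L^{-c_1j}$.
\end{proposition}

\begin{proposition}\label{flat}
For every $\sigma\in(0,1)$ there are $\delta\in(0,\sigma)$ and an even integer $h\ge2$ such that $\|\lambda_{p,\delta}^{*h}\|_{\ell^2}^2\le L^{-(1-\sigma)p}$ for all large $p$.
\end{proposition}

\subsection{Equidistribution of $F_j$}
We may assume $Q\ge\max_{\E}|\pi_\theta|$. The operator
$$
Tg(s)=\frac1L\sum_{a,b\in\A}g(Ls+\pi_\theta z_a-\pi_\theta z_b)
$$
then preserves integrals and the property of being supported in $[-Q,Q]$. Moreover,
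\begin{equation}\label{T}
\int g\,dF_{j+p}=\int T^pg\,dF_j,\qquad
\widehat{T^pg}(\xi)=\widehat g(L^{-p}\xi)\,|\Phi_p(\xi)|^2.
\end{equation}

Suppose first that $g$ is real, supported in $[-Q,Q]$, with $\int g=0$ and $\|g\|_{C^2}\le1$. Then $|\widehat g(\xi)|\le C\min(|\xi|,|\xi|^{-2})$. Write a large integer $n$ as $j+p$ with $p=\lceil n/2\rceil$, and let $F$ be the restriction of $F_j$ to $[-Q,Q]$. Take $\delta$ and $h$ from Proposition \ref{flat} with $\sigma=c_1/4$, where we may assume $c_1<1$.

Let $R$ be the part of $T^pg$ with frequencies $2L^{(1-\delta)p}\le|\xi|\le\frac12L^{(1+\delta)p}$. By \eqref{N} and \eqref{T},
$$
\|T^pg-R\|_\infty\le CL^{-\delta p}N(p).
$$
The function $R$ is real and $|\widehat R(\xi)|\le C\lambda_{p,\delta}(\lfloor\xi\rfloor)$. Hence the Fourier transform of $R^h$ has $L^2$ norm at most $C\|\lambda_{p,\delta}^{*h}\|_{\ell^2}$, and it is supported in $[-S,S]$, $S=hL^{(1+\delta)p}$. The Fej\'er kernel and Proposition \ref{nonconc} give
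$$
\int_{-S}^S|\widehat F|^2\le CS\,F(\R)\sup_{|I|=1/S}F(I)\le CL^{(1+\delta)p}N(j)L^{-c_1j}.
$$
By Parseval's identity and the Cauchy--Schwarz inequality,
$$
\Big(\int R^h\,dF\Big)^2\le CL^{(\sigma+\delta)p}N(j)L^{-c_1j}\le CL^{-c_1p/3}.
$$
Since $h$ is even and $F(\R)=L^{o(p)}$, H\"older's inequality yields
\begin{equation}\label{meanzero}
\Big|\int g\,dF_n\Big|=\Big|\int T^pg\,dF\Big|\le CL^{-cn}.
\end{equation}

Now fix a smooth $g_0\ge0$ of integral $1$, supported in $[-Q,Q]$. Applying \eqref{meanzero} to $Tg_0-g_0$ shows that $\int g_0\,dF_n$ converges exponentially fast to some $\varrho\ge0$. Applying it to $g-(\int g)g_0$ gives the estimate of Theorem \ref{pairs} with $\|g\|_{C^2}$ in place of $\operatorname{Lip}(g)$. Thus $\varrho$ does not depend on $Q$, and the $F_n$ are uniformly bounded on each bounded interval. Mollifying a Lipschitz function at scale $L^{-cn/2}$ proves Theorem \ref{pairs}.

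\subsection{The estimate from below}
Sorting pairs of words by the first place where they differ, we find
$$
\|f_{n,\theta}\|_2^2=2+\sum_{j=1}^n\int(2-|s|)_+\,dF_j(s)=4\varrho n+O(1).
$$
This is \eqref{L2}. Since $\int f_{n,\theta}=2$, the lower bound in Theorem \ref{main} follows from the Cauchy--Schwarz inequality.

Suppose that $\varrho=0$. Then $f_{n,\theta}$ is bounded in $L^2$ and tends weakly to $2\nu$, so $|\pi_\theta\G|>0$. Lagarias and Wang \cite{LW} proved that if a self-similar subset of $\R$ with $L$ digits and ratio $1/L$ has positive length, then the differences of its digits are rational multiples of one another. This contradicts the independence of $d$ and $d'$. Hence $\varrho>0$.

\subsection{Correlations between distinct discs}
Fix a smooth even function $\varphi$ of integral $1$, positive on $(-1,1)$ and zero elsewhere. Put $\varphi_l=L^l\varphi(L^l\cdot)$, $\psi_l=\varphi_{l+1}-\varphi_l$, and
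$$
R_l(s)=\int(\psi_l*\nu)(t)\,(\psi_l*\nu)(t+s)\,dt.
$$
Each of $\varphi_l*\nu$ and $f_{l,\theta}$ is dominated by a bounded sum of translates of the other. So \eqref{L2} gives
\begin{equation}\label{growth}
cl\le\|\varphi_l*\nu\|_2^2\le Cl\qquad(l\ge1).
\end{equation}

\begin{lemma}\label{cross}
For all $j,P\ge1$ we have $\int|R_P|\,dF_j\le CL^{-cP}$.
\end{lemma}

\begin{proof}
The functions $R_q$ are supported in a fixed interval, and $\operatorname{Lip}(R_q)\le CL^{2q}$. Lemma \ref{digits} gives $|\widehat\nu(\xi)|\le C|\xi|^{-c}$, and $|\widehat\psi_q(\xi)|\le C\min(1,L^{-q}|\xi|)$. With \eqref{growth} this yields
$$
\|R_q\|_1^2\le C\|R_q\|_2^2\le C\|\widehat\psi_q\widehat\nu\|_\infty^2\,\|\psi_q*\nu\|_2^2\le CL^{-cq}.
$$
Comparing Fourier transforms, $R_P=T^{P-q}R_q$ for $q\le P$. The operator $T$ is positive, so Theorem \ref{pairs} gives
$$
\int|R_P|\,dF_j\le\int|R_q|\,dF_{j+P-q}\le\varrho\|R_q\|_1+CL^{2q-c(P-q)}.
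$$
Take for $q$ the integer part of a small multiple of $P$.
\end{proof}

\subsection{The estimate from above}
Let $n$ be large and $P_0=\lceil C_1\log n\rceil$, with $C_1$ a large constant. By \eqref{growth} there is $C_2$ such that $\sum_{P_0\le P<C_2P_0}\|\psi_P*\nu\|_2\ge c\sqrt{P_0}$. Fix $P$ in this range with
$$
R_P(0)=\|\psi_P*\nu\|_2^2\ge c/\log n.
$$

Choose a maximal set $W\subset\A^n$ for which the points $x_w$, $w\in W$, are $L^{-n}$-separated, and put $\m=L^{-n}\#W$. Then $c/n\le|\pi_\theta\G_n|\le4\m$. For $k\le n$, let $\omega_k$ be the $\mu$-probability, conditional on the first $k$ letters, that an infinite word begins with an element of $W$. Let $\nu_k$ be the image of $\omega_k\,d\mu$ under $w\mapsto x_w$. It has mass $\m$, and the separation of $W$ implies
\begin{equation}\label{bounded}
\nu_k(I)\le C|I|\qquad\text{whenever }|I|\ge L^{-k}.
\end{equation}
We will see that $\nu_{l-P}$ oscillates at each scale $L^{-l}$, and that $\nu_n$ cannot do the same unless $\m$ is small. Below, $P\le l\le n-P$.

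Put $k=l-P$. We have $\psi_l*\nu_k(t)=\sum_{v\in\A^k}\omega_k(v)(\psi_P*\nu)(L^k(t-x_v))$. Expanding the square and using $0\le\omega_k\le1$ and Lemma \ref{cross},
\begin{equation}\label{lower}
\|\psi_l*\nu_{l-P}\|_2^2\ge R_P(0)\int\omega_k^2\,d\mu-\sum_{j=1}^k\int|R_P|\,dF_j
\ge\frac{c\,\m^2}{\log n}-n^{-3}.
\end{equation}

For an upper bound we pass from $\nu_n$ to $\nu_{l-P}$ in three steps. First, $\sum_{l<n}|\widehat\psi_l(\xi)|^2\le C(1+L^{-2n}\xi^2)^{-1}$, so by \eqref{bounded}
\begin{equation}\label{u1}
\sum_l\|\psi_l*\nu_n\|_2^2\le C\iint L^ne^{-L^n|s-t|}\,d\nu_n(s)\,d\nu_n(t)\le C\m.
\end{equation}
Second, $\omega_n-\omega_{l+P}$ has mean zero on each cylinder of length $l+P$, and $\psi_l$ varies by at most $CL^{l-P}$ on the projection of such a cylinder. By \eqref{bounded}, the function $\psi_l*(\nu_n-\nu_{l+P})$ is at most $CL^{-P}$ in modulus, and its $L^1$ norm is at most $CL^{-P}\m$. Thus
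\begin{equation}\label{u2}
\sum_l\|\psi_l*(\nu_n-\nu_{l+P})\|_2^2\le CnL^{-2P}\m\le C\m.
\end{equation}
Third, $|\psi_P|*\nu\le CN(P)$, and so \eqref{bounded} gives $|\psi_l|*(\nu_{l-P}+\nu_{l+P})\le CN(P)$. By the Cauchy--Schwarz inequality,
$$
\|\psi_l*(\nu_{l+P}-\nu_{l-P})\|_2^2\le CN(P)\int\frac{(\omega_{l+P}-\omega_{l-P})^2}{\omega_{l+P}+\omega_{l-P}}\,d\mu.
$$
Since $(x-y)^2/(x+y)\le2(x\log(x/y)-x+y)$, the last integral is at most $2(E_{l+P}-E_{l-P})$, where $E_k=\int\omega_k\log\omega_k\,d\mu$. The sequence $E_k$ increases from $\m\log\m$ to $0$. Therefore
\begin{equation}\label{u3}
\sum_l\|\psi_l*(\nu_{l+P}-\nu_{l-P})\|_2^2\le CN(P)P\,\m\log(1/\m).
\end{equation}

Sum \eqref{lower} over $l$ and compare with \eqref{u1}--\eqref{u3}. Recalling that $\m\ge c/n$, we obtain
$$
\m\le\frac{CN(P)\log^3n}{n}.
$$
As $P\le C\log n$, we have $N(P)=n^{o(1)}$. This is the upper bound in Theorem \ref{main}. The assertion about dimension is Lemma \ref{dimzero}.

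\section{Combinatorial part}\label{sec:comb}

We now prove Proposition \ref{nonconc}. Because the pieces of $\G$ are disjoint, there is $c_0>0$ such that
\begin{equation}\label{sep}
c_0L^{-k}\le|y_w-y_{\tilde w}|\le CL^{-k}
\end{equation}
whenever two words of equal length first differ at place $k$. The next lemma says that a translation which matches many centers changes few of their letters. Compare the results of \cite{EKM} on intersections of a self-similar set with its copies.

\begin{lemma}\label{match}
For every $\gamma>0$ there is $c>0$ such that the following holds for large $m$. Let $\Omega\subset\A^m\times\A^m$, and suppose that the vectors $y_w-y_{w'}$, $(w,w')\in\Omega$, form a set of diameter less than $c_0L^{-m}$. Then at most $L^{(1-c)m}$ pairs in $\Omega$ differ in more than $\gamma m$ places.
\end{lemma}

\begin{proof}
By \eqref{sep}, each word of a pair in $\Omega$ determines the other. Any two pairs satisfy
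\begin{equation}\label{par}
y_{\tilde w}-y_w=y_{\tilde w'}-y_{w'}+O(L^{-m}).
\end{equation}
Let $r$ be a large constant, and write $w|l$ for the prefix of length $l$. Call $l\le m-r$ \emph{full} for $(w,w')$ if every extension of $w|l$ by $r$ letters begins the first word of some pair in $\Omega$, and every such extension of $w'|l$ begins the second word of some pair. Relabel the alphabet so that, for some vector $v$, we have $\langle z_1,v\rangle<\langle z_a,v\rangle$ for all $a\ne1$. Put $t_l=\sum_{k>l}L^{l-k}(z_{w'_k}-z_{w_k})$.

\smallskip
(a) \emph{If $l-1$ is full and $w_k=1$ for $|k-l|\le C_3$, with $C_3$ a large constant, then $w'_l=1$.} Otherwise take a pair in which $\tilde w'$ begins with $w'|(l-1)$ followed by $r$ ones. Then $\langle y_{\tilde w'}-y_{w'},v\rangle\le-cL^{-l}$. By \eqref{sep} and \eqref{par}, $\tilde w$ agrees with $w$ before place $l-C_3$. Hence $\langle y_{\tilde w}-y_w,v\rangle\ge-CL^{-l-C_3}$, which contradicts \eqref{par}.

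\smallskip
(b) \emph{If $l$ is full and $|t_l|\le c_0/2$, then $|t_l|\le CL^{-r}$.} Let the letter $a$ maximize $\langle z_a,t_l\rangle$. Take a pair in which $\tilde w$ begins with $w|l$ followed by $r$ letters $a$. By \eqref{par},
$$
y_{\tilde w'}=y_{w'|l}+L^{-l}\Big(t_l+\frac{z_a}{L-1}+O(L^{-r})\Big).
$$
Comparison with the word $w'|l\,aa\dots a$ shows, by \eqref{sep}, that $\tilde w'$ begins with $w'|l$. Taking the component along $t_l$ and using the choice of $a$ proves (b).

\smallskip
If $|t_l|\le CL^{-r}$, then $w_{l+1}=w'_{l+1}$ by \eqref{sep}, and so $|t_{l+1}|=L|t_l|\le c_0/2$. Thus (a) and (b) provide a constant $r'$ with the following property. After a run of $r'$ ones in $w$, the two words agree for as long as all places since the start of the run have been full.

It remains to count. Reveal a uniformly random word $r$ letters at a time. Whenever its prefix has a missing extension, it leaves the set of first words with probability at least $L^{-r}$. The same is true for second words. Hence at most $2rL^m(1-L^{-r})^{\e m/r}$ pairs have more than $2\e m$ places $l\le m-r$ which are not full.

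Next fix $S$ large in terms of $\gamma$. By Chernoff's inequality, all but $L^{(1-c)m}$ words have at most $\gamma m/2$ places which are not preceded by a run of $r'$ ones starting within distance $S$. The remaining pairs differ in at most $\gamma m/2+2\e m(S+1)+O(1)$ places. Choose $\e$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonconc}]
Let $M=\lceil6/\kappa\rceil$. Divide the places $1,\dots,j$ into $M$ consecutive blocks, with lengths between $j/(2M)$ and $\kappa j/3$, and number the blocks starting from the end of the word.

We choose $\gamma_M\ge\dots\ge\gamma_1>0$, beginning with $\gamma_M=\kappa/M$. Given $\gamma_r$, Lemma \ref{match} provides $c_r'>0$ such that, for a block of length $m$, its bound for the pairs differing in more than $\gamma_rj$ places is at most $L^{m-c_r'j}$. Choose $\gamma_{r-1}$ so small that at most $L^{c_r'j/2}$ sequences in $\E^j$ have no more than $M\gamma_{r-1}j$ nonzero terms.

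Consider a pair $(w,w')$ contributing to $F_j(I)$. The vector $z=L^j(y_w-y_{w'})$ satisfies $|z|\ge c_0L^{j-1}$ and $|\pi_\theta z|\le Q$. By \eqref{D} the words differ in more than $\kappa j$ places. So there is a least $r$ such that they differ in more than $\gamma_rj$ places of block $r$. Suppose that this block has length $m$ and is preceded by $i$ places.

There are at most $CL^iN(i)$ choices for the two prefixes of length $i$, since their projected centers are within $CL^{-i}$ of each other. There are at most $L^{c'_rj/2}$ choices for the sequence of differences $z_{w_k}-z_{w_k'}$ following block $r$, and each is realized by at most $L^{j-i-m}$ pairs of suffixes.

Fix these data, and let $u,u'\in\A^m$ be the parts of $w,w'$ in block $r$. The number $x_u-x_{u'}$ is confined to an interval of length $L^{-j}$. If two possible vectors $y_u-y_{u'}$ were at least $c_0L^{-m}$ apart, then $L^j$ times their difference would violate \eqref{D}, because $2m\le\kappa j$. So Lemma \ref{match} applies and leaves at most $L^{m-c'_rj}$ choices for $(u,u')$. Altogether
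$$
F_j(I)\le C\max_{i\le j}N(i)\sum_{r=1}^ML^{-c'_rj/2},
$$
and \eqref{N} finishes the proof.
\end{proof}

\section{The additive-combinatorial part}\label{sec:add}

In this section we prove Proposition \ref{flat}. The inverse theorem of Section \ref{sec:lemmas} implies that a measure which branches at most scales spreads out under convolution; compare \cite{RS}. The difficulty is to show that no substantial part of $\lambda_{p,\delta}$ can fail to branch on a positive proportion of scales. On such scales the digits of both $\xi d$ and $\xi d'$ would have to vanish, and we rule this out with an estimate of sum-product type.

\subsection{Digits of a frequency}
Write $[t]$ for a nearest integer to $t$, and put $a_l(t)=[L^{-l}t]-L[L^{-l-1}t]$. Then $|a_l(t)|\le L$ and
\begin{equation}\label{expand}
[t]=\sum_{l=0}^{p-1}a_l(t)L^l+L^p[L^{-p}t].
\end{equation}
Call $l\ge0$ \emph{active} for $\xi$ if $a_l(\xi d)\ne0$ or $a_l(\xi d')\ne0$. In that case one of $L^{-l-1}\xi d$, $L^{-l-1}\xi d'$ is at distance at least $1/(2L)$ from $\Z$. Hence
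\begin{equation}\label{active}
|\phi(L^{-l-1}\xi)|\le1-c\qquad\text{if $l$ is active for $\xi$.}
\end{equation}
The following is a form of the Erd\H{o}s--Kahane argument (see \cite{S1}).

\begin{lemma}\label{digits}
If $|\xi|$ is large, at least $c\log|\xi|$ places are active for $\xi$. Consequently $|\widehat\nu(\xi)|\le C|\xi|^{-c}$.
\end{lemma}

\begin{proof}
The vector $z=[\xi d']\zeta-[\xi d]\zeta'$ satisfies $|z|\ge c|\xi|$ and $|\pi_\theta z|\le C$. By \eqref{expand} it is a sum of vectors from $L^l\E$, $l\le\log_L|\xi|+C$, with at most $2L$ terms for each active place. Now use \eqref{D} and \eqref{active}.
\end{proof}

\subsection{A sum-product estimate for sets of digits}
Let $U_k,U_k'$, $k\ge0$, be independent and uniform on $\{0,\dots,L-1\}$. For a set $J\subset\Z$ bounded above, put $J^+=J\cap[0,\infty)$ and
$$
Y_J=\sum_{k\in J^+}L^k(U_kd+U_k'd'),\qquad \ex(J)=H(\lfloor Y_J\rfloor)-\#J^+.
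$$
Here $H$ is Shannon entropy to base $L$. The excess entropy $\ex(J)$ has four properties.

\smallskip
(E1) \emph{We have $\ex(J)\ge-C$, and $\ex(J)\le C$ if $J^+$ is an initial interval of nonnegative integers.} For the first bound, condition on the $U_k'$. For the second, use the size of $Y_J$.

\smallskip
(E2) \emph{Both $\ex(J\cap J')$ and $\ex(J\cup J')$ are at most $\ex(J)+\ex(J')+C$.} Independent discrete variables satisfy the Kaimanovich--Vershik inequality \cite{KV},
$$
H(X+Y+Z)+H(Y)\le H(X+Y)+H(Y+Z).
$$
Apply it to the integer parts of $Y_{J\setminus J'}$, $Y_{J\cap J'}$, $Y_{J'\setminus J}$, and use (E1).

\smallskip
(E3) \emph{For integers $t\ge0$ we have $\ex(J-t)\le\ex(J)+C$.} Write $Y_{J\cup[0,t)}=L^tY'+Y''$, where $Y'$ is distributed as $Y_{J-t}$ and $Y''=Y_{[0,t)}$. The integer part of this sum determines $\lfloor Y'\rfloor$ up to boundedly many choices. Its entropy conditional on $Y'$ is at least $t-C$. Hence $\ex(J-t)\le\ex(J\cup[0,t))+C$, and (E1), (E2) apply.

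\smallskip
(E4) \emph{If $j$ is large, $J\subset[0,j]$ and $\#J\le\kappa j/(2L)$, then}
$$
\ex(J)\ge\#(J\cap[3j/4,j])-C.
$$
Condition on the $U_k'$ with $k<3j/4$. Two outcomes of the other variables give values of $Y_J$ differing by $\pi_\theta(a\zeta+b\zeta')$, with $(a,b)\ne(0,0)$. If $b=0$, this is at least $|d|$ in modulus. Otherwise $|b|\ge L^{3j/4}$, and it is at least $1$ in modulus by \eqref{D}.

\smallskip
In the rest of this section $p\to\infty$ along a sequence, to which the notation $o(p)$ refers. Intervals are intervals of integers where appropriate.

\begin{lemma}\label{sumprod}
Let $J\subset[0,p)$ be a union of $o(p)$ intervals with $\ex(J)\le o(p)$, and let $k=\#J$. Then $\#(J\cap[k,p))=o(p)$.
\end{lemma}

\begin{proof}
Suppose that $\#(J\cap[k,p))\ge\sigma p$ along a subsequence, with $\sigma>0$. Then also $\#([0,k)\setminus J)\ge\sigma p$. Put
$$
\alpha=\frac{\kappa}{8L},\qquad K=\lceil5/\alpha\rceil,\qquad\gamma=\frac{\sigma}{4K},\qquad j=\lfloor\gamma p\rfloor.
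$$
Let $\bar J=J\cup(-\infty,j]$, so that $\ex(\bar J)\le o(p)$. Define
$$
\Delta(t)=\#\{x\in\bar J:x-t\notin\bar J\}.
$$
This function is subadditive, $\Delta(1)=o(p)$, and $\Delta(-t)=\Delta(t)+t$ for $t\ge0$. At least $\sigma p/2$ points below $k$ are missing from $\bar J$, and at least $\sigma p/2$ points above $k+\sigma p/3$ belong to it. So some $t^*\in[\sigma p/3,p]$ has $\Delta(t^*)\ge\sigma^2p/4$.

We claim that, for a small constant $\tau>0$, the set $V=\{0\le t\le j:\Delta(t)\le\tau p\}$ has at most $\alpha j$ elements. Suppose not, and let $t_0=\max V$. The image of $V$ in $\Z/t_0\Z$ contains $0$ and $1$ and has at least $\alpha t_0/2$ elements. If its $K$-fold sum were not the whole group, Kneser's theorem \cite{TV} would give that sum at least $K\alpha t_0/4>t_0$ elements, which is absurd. Since $t^*\ge Kj$, it follows that $t^*$ is a sum of $K$ elements of $V$ and at most $2/(\alpha\gamma)$ copies of $t_0$. For small $\tau$ this contradicts the subadditivity of $\Delta$. The claim is proved.

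Starting from $J_0=[0,j]$, we now intersect with shifts of $\bar J$ until (E4) applies. Write $J_0'=J_0\cap[3j/4,j]$. For $x,y\in[0,j]$, exactly $\Delta(x-y)$ integers $t$ satisfy $x+t\in\bar J$ and $y+t\notin\bar J$, and they all lie in $(0,p)$. Suppose that $\#J_0>4\alpha j$. For each $x$, the claim shows that at least half of the $y\in J_0$ have $\Delta(x-y)>\tau p$. Averaging over $x\in J_0'$, $y\in J_0$ and $t$, we find $t>0$ with
$$
\frac{\#(J_0'\cap(\bar J-t))}{\#J_0'}\cdot\frac{\#(J_0\setminus(\bar J-t))}{\#J_0}\ge\frac\tau2.
$$
Replace $J_0$ by $J_0\cap(\bar J-t)$. This removes a proportion at least $\tau/2$ of $J_0$ and keeps a proportion at least $\tau/2$ of $J_0'$.

After a number of steps bounded independently of $p$, we have $\#J_0\le4\alpha j=\kappa j/(2L)$ and $\#J_0'\ge cp$. By (E1)--(E3), $\ex(J_0)\le o(p)$. This contradicts (E4).
\end{proof}

\subsection{Convolution with the Riesz product}

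\begin{lemma}\label{step}
For every $\sigma\in(0,1)$ there is $\delta>0$ such that the following holds for large $p$. If $\eta$ is a probability measure on the integers $|i|\le L^{(1+\delta)p}$ and $\|\eta\|_2^2\ge L^{-(1-\sigma)p}$, then $\|\eta*\lambda_{p,\delta}\|_2\le L^{-\delta p}\|\eta\|_2$.
\end{lemma}

\begin{proof}
Call $\beta\ge0$ \emph{bad} if there are sequences $p\to\infty$, $\delta\to0$, and probability measures $\eta$ on the integers $|i|\le L^{p+o(p)}$, such that $\lambda=\lambda_{p,\delta}$ satisfies
\begin{equation}\label{bad}
\|\eta\|_2^2\ge L^{-\beta p-o(p)},\qquad\|\eta*\lambda\|_2\ge L^{-o(p)}\|\eta\|_2.
\end{equation}
If the lemma fails, then $1-\sigma$ is bad. By a diagonal argument there is a least bad $\beta$, and $\beta<1$. Fix sequences for this $\beta$. By \eqref{N} and \eqref{bad}, $\|\lambda\|_1=L^{o(p)}$ and $\|\lambda\|_1\ge L^{-o(p)}$.

\smallskip
\emph{Step 1: the scales where $\lambda$ branches.} Apply Theorem \ref{inverse} to $\eta$ and $\lambda/\|\lambda\|_1$. We use a cyclic group of order $2^{\ell D}=L^{p+o(p)}$, greater than $L^p$ and large enough to avoid wrapping, and let $\e\to0$ and $D\to\infty$ so slowly that $D=o(p)$. We get a set $X$ with $\lambda(X)\ge L^{-o(p)}$, and a set of scales $\mathcal S$.

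Divide $[0,p)$ into blocks $I=[k,k')$ with lengths between $m$ and $2m$, where $m\to\infty$ and $m=o(D)$. Let $J$ be the union of the blocks for which $[L^k,L^{k'}]$ meets some $[2^{sD},2^{(s+1)D}]$, $s\in\mathcal S$. Then
\begin{equation}\label{sizeJ}
\#J\le\beta p+o(p).
\end{equation}
For any other block, the part of $X$ in an interval of length $L^{k'}$ meets at most four $L$-adic intervals of length $L^k$. Losing a factor $L^{o(p)}$ in $\lambda(X)$, we may assume that $X$ lies in one $L$-adic interval of length $L^p$.

\smallskip
\emph{Step 2: at the other scales the digits vanish.} For $i\in X$ choose $\xi_i\in[i,i+1]$ with $|\Phi_p(\xi_i)|^2=\lambda(i)$. For a block $I=[k,k')$ put $W_I(\xi)=|\Phi_{k'-k}(L^{-k}\xi)|^2$, so that $|\Phi_p|^2=\prod_IW_I$. We sum over $X$ one block at a time, starting from the smallest scale. For blocks in $J$ we use \eqref{N}, and for the others the bound of four intervals. This gives
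$$
\sum_{i\in X}\prod_{I\subset J}W_I(\xi_i)\le4^{p/m}\prod_{I\subset J}CN(\#I)=L^{o(p)}.
$$
But $\sum_{i\in X}\prod_IW_I(\xi_i)\ge L^{-o(p)}$. After discarding at most half of the mass of $X$, we therefore have $\prod_{I\not\subset J}W_I(\xi_i)\ge L^{-o(p)}$ for every $i\in X$. By \eqref{active} and $|\xi_i|=L^{p+o(p)}$,
\begin{equation}\label{few}
\text{only $o(p)$ places outside $J$ are active for $\xi_i$.}
\end{equation}
There are thus only $L^{o(p)}$ possibilities for the digits $a_l(\xi_id)$, $a_l(\xi_id')$, $l\notin J$. Shrinking $X$ once more, we may assume that these digits do not depend on $i$.

\smallskip
\emph{Step 3: use of minimality.} Put $Q_0=1+|d|+|d'|$ and, for $1\le r\le4$,
\begin{align*}
A_r&=\Big\{\sum_{l\in J}c_lL^l:\ c_l\in\Z,\ |c_l|\le rL\Big\},\\
B_r&=\{i\in\Z:\ \dist(id,A_r)\le rQ_0,\ \dist(id',A_r)\le rQ_0\}.
\end{align*}
By \eqref{expand} we have $X-X\subset B_2$, and clearly $B_2+B_2\subset B_4$.

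A block $[k,k')$ contributes $L^kn$ to an element of $A_r$, where $|n|\le2rL^{k'-k}$. Classify the elements by the values $\lfloor n/L^{k'-k}\rfloor$ in all blocks. This splits $A_r$ into $L^{o(p)}$ classes. Each has at most $L^{\#J}$ elements and has its difference set in $A_1$. Classifying also the errors in the definition of $B_4$, we split $B_4$ into $L^{o(p)}$ classes with difference sets in $B_2$. Hence
$$
\#A_3\le L^{\#J+o(p)},\qquad\#B_4\le L^{o(p)}\#B_2.
$$

Let $\eta'$ be the uniform probability measure on $B_2$. The measure $\eta'*(\lambda\chi_X)$ has mass at least $L^{-o(p)}$ and is carried by a translate of $B_4$. So $\|\eta'*\lambda\|_2\ge L^{-o(p)}\|\eta'\|_2$. Since $\beta$ is the least bad number, \eqref{sizeJ} gives
$$
\#B_2\ge L^{\beta p-o(p)}\ge L^{\#J-o(p)}.
$$

\smallskip
\emph{Step 4: the contradiction.} Each $i\in B_2$ gives a pair $(a,b)\in A_2\times A_2$, with $a$ close to $id'$ and $b$ close to $-id$, such that $|ad+bd'|\le C$. Each pair arises boundedly many times. So the set $V$ of these pairs has at least $L^{\#J-o(p)}$ elements.

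Take points $(a,b)\in A_1\times A_1$ whose values $ad+bd'$ are $3C$-separated. The translates of $V$ by these points are disjoint subsets of $A_3\times A_3$. Thus $dA_1+d'A_1$ meets at most $C(\#A_3)^2/\#V\le L^{\#J+o(p)}$ intervals $[i,i+1)$. This set contains all values of $Y_J$, so $\ex(J)\le o(p)$.

Let $k=\#J$ and $i\in X$. By Lemma \ref{sumprod} and \eqref{few}, only $o(p)$ places $l\ge k$ are active for $\xi_i$. Equivalently, only $o(p)$ places are active for $L^{-k}\xi_i$. But $|L^{-k}\xi_i|\ge L^{(1-\beta)p-o(p)}$ and $\beta<1$. This contradicts Lemma \ref{digits}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Let $\delta_0$ be given by Lemma \ref{step} for $\sigma/2$. Put $h=2\lceil1/\delta_0\rceil$, choose $0<\delta<\min(\delta_0,\sigma/(8h))$, and write $\lambda=\lambda_{p,\delta}$. For large $p$ we have $\lambda\le\lambda_{p,\delta_0}$ and $\|\lambda\|_1\le L^{2\delta p}$, and the powers $\lambda^{*k}$, $k\le h$, are supported in $|i|\le L^{(1+\delta_0)p}$.

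If the normalized power $\lambda^{*k}$ satisfies the hypothesis of Lemma \ref{step} for every $0\le k<h$, then $\|\lambda^{*h}\|_2\le L^{-h\delta_0p}\le L^{-p}$. If the hypothesis fails for some $k$, Young's inequality gives
$$
\|\lambda^{*h}\|_2^2\le\|\lambda\|_1^{2h}L^{-(1-\sigma/2)p}\le L^{-(1-\sigma)p}.\qedhere
$$
\end{proof}

\section{Some standard lemmas}\label{sec:lemmas}

\subsection{The exceptional directions}

\begin{lemma}\label{dimzero}
The set of directions which are not admissible has Hausdorff dimension zero.
\end{lemma}

\begin{proof}
Fix a small $\kappa>0$. The number of vectors $z$ considered in \eqref{D} is at most
$$
\binom{(j+1)\#\E+\lfloor\kappa j\rfloor}{\lfloor\kappa j\rfloor}\le CL^{\e(\kappa)j},
$$
where $\e(\kappa)\to0$ as $\kappa\to0$. For each of them, \eqref{D} fails only on two arcs of length at most $CL^{(\kappa-1/2)j}$. A direction which is not admissible lies in such an arc for infinitely many $j$. The dimension is therefore at most $\e(\kappa)/(1/2-\kappa)$, for every small $\kappa$.
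\end{proof}

\subsection{Two theorems of Shmerkin}
The first is \cite[Theorem 1.11 and Lemma 1.7]{S2}, in the case of a self-similar measure with equal weights.

\begin{theorem}\label{frostman}
Suppose that, for some $C$ and infinitely many $m$, we have $|x_w-x_{w'}|\ge L^{-Cm}$ for all distinct $w,w'\in\A^m$. Then $\nu(I)\le C_\e|I|^{1-\e}$ for every $\e\in(0,1)$ and every interval $I$.
\end{theorem}

The second is the part of the inverse theorem \cite[Theorem 2.1]{S2} that we need, for $q=2$. It belongs to the line of results begun by Bourgain \cite{B} and Hochman \cite{H}.

\begin{theorem}\label{inverse}
Given $\e>0$ and $D_0$, there are an integer $D\ge D_0$ and $\tau>0$ such that the following holds for large $\ell$. Let $\eta,\lambda$ be probability measures on $\Z/2^{\ell D}\Z$ with $\|\eta*\lambda\|_2\ge2^{-\tau\ell D}\|\eta\|_2$. After a translation of $\lambda$, there are $X\subset\operatorname{supp}\lambda$ and $\mathcal S\subset\{0,\dots,\ell-1\}$ with
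$$
\lambda(X)\ge2^{-\e\ell D},\qquad D\,\#\mathcal S\le\log_2\|\eta\|_2^{-2}+\e\ell D,
$$
such that, for $s\notin\mathcal S$, the part of $X$ in any dyadic interval of length $2^{(s+1)D}$ lies in a single dyadic interval of length $2^{sD}$.
\end{theorem}

\subsection{Stacks and exponential sums}
The $L^2$ estimate in the next proof is essentially the one derived in \cite{BV1} from the Carleson embedding theorem.

\begin{lemma}\label{sieve}
If $\theta$ is admissible, then \eqref{N} holds.
\end{lemma}

\begin{proof}
Let $w\ne w'$ be words of large length $m$, and let $j=\lceil3m/\kappa\rceil$. By \eqref{sep}, condition \eqref{D} applies to $L^j(y_w-y_{w'})$ and gives $|x_w-x_{w'}|\ge L^{-j}$. Theorem \ref{frostman} then shows that $N(m)=L^{o(m)}$.

Let $|I|\le L^m+1$. Majorize $\chi_I$ by a Fej\'er kernel whose Fourier transform is supported in $[-L^{-m},L^{-m}]$ and bounded by $CL^m$. For bounded coefficients $c_w$ this gives
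$$
\int_I\Big|L^{-m}\sum_{w\in\A^m}c_we^{-2\pi i\xi x_w}\Big|^2d\xi\le CN(m).
$$
Apply this to $\Phi_m$ and to its derivative, and use $\max_{[i,i+1]}|g|^2\le2\int_i^{i+1}(|g|^2+|g'|^2)$.
\end{proof}

\section{Discussion}\label{sec:disc}

The condition on digits cannot be replaced by an ordinary Diophantine condition. Consider the gasket, and the direction in which $z_1,z_2,z_3$ project to $0,1,u$, up to an affine change of the line. Take
$$
u=\sum_{i\ge1}3^{-A^i},\qquad A\ge3\text{ an integer}.
$$
This number has finite irrationality exponent, so the hypothesis of Theorem \ref{frostman} holds.

\begin{proposition}
If $A$ is large in terms of $\e>0$, then for this direction $|\pi_\theta\G_n|\le\exp(-n^{1-\e})$ for all large $n$.
\end{proposition}

\begin{proof}
Since $|\pi_\theta\G_{n'}|\le C|\pi_\theta\G_n|$ for $n'\ge n$, it suffices to treat $n=A^r$, with a smaller $\e$. For $1\le k\le n/2$ consider the set of places $\{k,k+A,\dots,k+A^{r-1}\}$. A greedy choice gives at least $n/(4r^2)$ disjoint sets of this kind. Filling one of them with the digits $(u,0,\dots,0)$ or with $(0,1,\dots,1)$ produces values of $x_w$ which differ by at most $3^{-n}$.

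In a random word, each chosen set carries one of these two fillings with probability $2\cdot3^{-r}$, independently of the others. The expected number $M$ of sets that do is at least $n^{1-\e/2}$ when $A$ and $r$ are large. All but a proportion $e^{-M/8}$ of the words have at least $M/2$ such sets. Exchanging the two fillings divides these words into classes of size at least $2^{M/2}$, and each class projects into an interval of length $Cn3^{-n}$. Hence $|\pi_\theta\G_n|\le C(e^{-M/8}+n2^{-M/2})$.
\end{proof}

Two matters are left open. First, we have not removed the factor $n^\e$ from the upper bound in Theorem \ref{main}. Apart from logarithms, it is the height $N(P)$ of the tallest stack after $P\approx\log n$ generations. We expect that a version of Theorem \ref{pairs} for triples would give the exact order $1/n$.

Second, we cannot verify admissibility for any particular algebraic slope. For the gasket, Lemma \ref{digits} shows that an admissible $u$ has a positive proportion of nonzero ternary digits, and this is not known even for $\sqrt2$. The proposition shows that some hypothesis on digits is needed for a general slope.

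\begin{thebibliography}{99}

\bibitem{BaV} M. Bateman, A. Volberg, \emph{An estimate from below for the Buffon needle probability of the four-corner Cantor set}, Math. Res. Lett. {\bf 17} (2010), 959--967.

\bibitem{BLV} M. Bond, I. {\L}aba, A. Volberg, \emph{Buffon's needle estimates for rational product Cantor sets}, Amer. J. Math. {\bf 136} (2014), 357--391.

\bibitem{BV1} M. Bond, A. Volberg, \emph{Buffon needles landing near Sierpinski gasket}, arXiv preprint, May 2009.

\bibitem{BV2} M. Bond, A. Volberg, \emph{Buffon's needle landing near Besicovitch irregular self-similar sets}, Indiana Univ. Math. J. {\bf 61} (2012), 2085--2109.

\bibitem{B} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. {\bf 112} (2010), 193--236.

\bibitem{EKM} M. Elekes, T. Keleti, A. M\'ath\'e, \emph{Self-similar and self-affine sets: measure of the intersection of two copies}, Ergodic Theory Dynam. Systems {\bf 30} (2010), 399--440.

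\bibitem{H} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. {\bf 180} (2014), 773--822.

\bibitem{JMMR} K. Jia, L. Mangiapanello, C. Marshall, V. Risner, \emph{Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets}, arXiv:2610.22908.

\bibitem{KV} V. Kaimanovich, A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. {\bf 11} (1983), 457--490.

\bibitem{K} R. Kenyon, \emph{Projecting the one-dimensional Sierpinski gasket}, Israel J. Math. {\bf 97} (1997), 221--238.

\bibitem{LW} J. C. Lagarias, Y. Wang, \emph{Tiling the line with translates of one tile}, Invent. Math. {\bf 124} (1996), 341--365.

\bibitem{MU} C. Marshall, I. Uriarte-Tuero, \emph{The Favard length of the four-corner Cantor set}, arXiv:2612.32861.

\bibitem{M} P. Mattila, \emph{Orthogonal projections, Riesz capacities, and Minkowski content}, Indiana Univ. Math. J. {\bf 39} (1990), 185--198.

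\bibitem{NPV} F. Nazarov, Y. Peres, A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, Algebra i Analiz {\bf 22} (2010), 82--97.

\bibitem{PS} Y. Peres, B. Solomyak, \emph{How likely is Buffon's needle to fall near a planar Cantor set?}, Pacific J. Math. {\bf 204} (2002), 473--496.

\bibitem{RS} E. Rossi, P. Shmerkin, \emph{On measures that improve $L^q$ dimension under convolution}, Rev. Mat. Iberoam. {\bf 36} (2020), 2217--2236.

\bibitem{S1} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. {\bf 24} (2014), 946--958.

\bibitem{S2} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. {\bf 189} (2019), 319--391.

\bibitem{TV} T. Tao, V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

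\end{thebibliography}

\end{document}
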